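\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newenvironment{pf}[1][\bfseries Proof]{\noindent{#1.} }{\hfill \rule{0.5em}{0.5em}\\}
\newcommand{\fim}{\hfill\rule{2mm}{2mm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\begin{document}
\title{Continuity and H\"older continuity of solutions for a class of quasilinear problems with arbitrary Orlicz growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the N-functions $\Phi$ for which De Giorgi's theorem holds for the class of quasilinear problems
\[
-\dv A(x,u,\nabla u)=0\quad\mbox{in}\quad\Omega\subset\R^N\quad(N\geq2),
\]
where $A$ has the growth of the $\Phi$-Laplacian and is only measurable in $x$. No doubling condition is assumed. Weak solutions are always locally bounded. They are all continuous if and only if $\int_1^\infty\widetilde\Phi(s)/\widetilde\Phi(\Lambda s)\,\frac{ds}{s}=\infty$ for every $\Lambda>1$, where $\widetilde\Phi$ is the complementary function. They are all locally H\"older continuous if and only if $\Phi(t)\geq t^p$ for some $p>1$ and all large $t$. In particular, $\int a(x)|\nabla u|\ln(1+|\nabla u|)\,dx$ has a bounded discontinuous local minimizer for some measurable $a$ lying between two positive constants.
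\end{abstract}

\section{Introduction}

This paper deals with the interior regularity of weak solutions of
\begin{equation}
-\dv A(x,u,\nabla u)=0\quad\mbox{in}\quad\Omega, \tag{$P$}\label{P}
\end{equation}
where $\Omega\subset\R^N$ is open, $N\geq2$, and $A$ grows like the derivative $g$ of an N-function $\Phi$. The model is
\begin{equation}
-\dv\Big(a(x)\,g(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=0, \tag{$P_a$}\label{Pa}
\end{equation}
with a measurable coefficient $1\leq a\leq L$. It is the Euler--Lagrange equation of
\[
I_a(u)=\int a(x)\Phi(|\nabla u|)\,dx .
\]
The coefficient describes a heterogeneous medium, and $\Phi$ describes its constitutive law. Some usual choices are

\medskip
\noindent{\it Power law materials:} $\Phi(t)=|t|^p/p$ with $p>1$,\\
{\it Plasticity with logarithmic hardening:} $\Phi(t)=|t|\ln(1+|t|)$,\\
{\it Fluids of Prandtl--Eyring type:} $\Phi(t)=\int_0^{|t|}(\sinh^{-1}s)^\beta ds$ with $\beta>0$.
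\medskip

For $\Phi(t)=t^2$, solutions are H\"older continuous by the theorem of De Giorgi \cite{DG}; see also Moser \cite{Mo}. The case $\Phi(t)=|t|^p$ is treated by Ladyzhenskaya and Ural'tseva \cite{LU}. The extension to N-functions such that both $\Phi$ and its complementary function $\widetilde\Phi$ satisfy the $\Delta_2$-condition goes back to Lieberman \cite{Li}, Moscariello and Nania \cite{MN}, and Mascolo and Papi \cite{MP2}. This double condition means that
\begin{equation}\label{lm}
1<l\leq\frac{t\,g(t)}{\Phi(t)}\leq m<\infty\quad\forall t>0 .
\end{equation}
Hypotheses of the same kind are kept in the later theory for generalized Orlicz growth, see for instance \cite{HHT,HKW}.

The second and third models above violate \eqref{lm}. Outside this range there are results on local boundedness \cite{MP1,CS}, and results on gradient regularity for integrands that are independent of $x$ or H\"older continuous in $x$ \cite{Ma,FM,DM}. Counterexamples for other kinds of nonuniform ellipticity can be found in \cite{Zh,Gu,DF}. For measurable coefficients, we have not found an answer to the following question, even when $\Phi(t)=|t|\ln(1+|t|)$:

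\begin{center}
{\it For which N-functions $\Phi$ is De Giorgi's theorem true?}
\end{center}

We answer it here, both for continuity and for H\"older continuity. Our starting point is the paper of Alves and Silva \cite{AS} on concentrating solutions for the $\Phi$-Laplacian. To get $L^\infty$-estimates without homogeneity, they run a De Giorgi iteration on level sets, in which Young's inequality and the bound $t^l\leq\Phi(t)+1$ reduce everything to a Sobolev inequality of power type \cite[Lemmas 3.5 and 3.6]{AS}. They assume \eqref{lm}. We use this idea with $l=1$ and with the comparison made at an adjustable slope, see \eqref{slope}. The iteration then has constants that do not depend on $\Phi$. We combine it with a version of Moser's logarithmic estimate, also independent of $\Phi$, in which the logarithm is replaced by the inverse of a barrier of Hopf type. The resulting decay of the oscillation is matched by an explicit construction in the plane.

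\begin{flushleft}\textbf{Conditions on $\Phi$:}\end{flushleft}
Throughout the paper we assume
\begin{description}
\item[$(\Phi_0)$] $\Phi(t)=\int_0^{|t|}g(s)\,ds$, where $g$ is an increasing homeomorphism of $[0,\infty)$.
\end{description}
We write
\[
h=g^{-1},\qquad \widetilde\Phi(s)=\int_0^{|s|}h(\tau)\,d\tau,\qquad G(t)=t\,g(t).
\]
The two conditions that decide regularity are
\begin{description}
\item[$(\Phi_1)$] $\displaystyle\int_1^\infty\frac{\widetilde\Phi(s)}{\widetilde\Phi(\Lambda s)}\,\frac{ds}{s}=\infty$ for every $\Lambda>1$.
\item[$(\Phi_2)$] There is $p>1$ such that $\Phi(t)\geq t^p$ for all large $t$.
\end{description}

\begin{flushleft}\textbf{Conditions on $A$:}\end{flushleft}
The map $A:\Omega\times\R\times\R^N\to\R^N$ is a Carath\'eodory function, and for some $L\geq1$,
\begin{description}
\item[$(A_1)$] $A(x,s,\xi)\cdot\xi\geq|\xi|\,g(|\xi|)$,
\item[$(A_2)$] $|A(x,s,\xi)|\leq L\,g(|\xi|)$.
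\end{description}
A {\it weak solution} of \eqref{P} is a function $u\in W^{1,1}_{loc}(\Omega)$ such that $G(|\nabla u|)\in L^1_{loc}(\Omega)$ and
\[
\int_\Omega A(x,u,\nabla u)\cdot\nabla\zeta\,dx=0\quad\forall\zeta\in C_0^\infty(\Omega).
\]
Continuity always refers to a suitable representative. The main result is the following.

\begin{thm}\label{T1}
Assume $(\Phi_0)$ and $(A_1)$-$(A_2)$. Then every weak solution of \eqref{P} is locally bounded. Moreover:
\begin{description}
\item[$a)$] If $(\Phi_1)$ holds, every weak solution of \eqref{P} is continuous. If $(\Phi_1)$ fails, there are a ball $B\subset\R^N$ and $a\in L^\infty(B)$, $a\geq1$, such that \eqref{Pa} has a bounded discontinuous weak solution in $B$. This solution is a local minimizer of $I_a$.
\item[$b)$] If $(\Phi_2)$ holds, every weak solution of \eqref{P} belongs to $C^{0,\alpha}_{loc}(\Omega)$, with $\alpha=\alpha(N,L,p)>0$. If $(\Phi_2)$ fails, there are a ball $B\subset\R^N$ and a measurable, bounded, symmetric matrix field $\mathcal A\geq Id$ such that
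\begin{equation}\label{matrix}
-\dv\Big(\mathcal A(x)\,g(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=0
\end{equation}
has a bounded weak solution in $B$ which is not H\"older continuous in any neighborhood of the center. If $\Phi\in\Delta_2$ near infinity, one can take $\mathcal A=a(x)Id$.
\end{description}
\end{thm}

Thus H\"older continuity needs no upper bound on $\Phi$, and the lower bound in \eqref{lm} can be replaced by $\Phi(t)\geq t^p$. The next statement locates the threshold for continuity.

\begin{corol}\label{C1}
For the logarithmic hardening and Prandtl--Eyring models, and also when $g(t)=t^{1/\ln\ln t}$ for large $t$, some functional $I_a$ has a bounded discontinuous local minimizer. When $g(t)=t^{1/\ln\ln\ln t}$ for large $t$, all weak solutions of \eqref{P} are continuous, but some are not locally H\"older continuous.
\end{corol}

By Lemma \ref{EL}, the positive statements apply to all locally bounded local minimizers of $I_a$. We do not treat quasiminimizers. We also do not know whether a scalar coefficient suffices in $b)$ when the $\Delta_2$-condition fails.

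\section{Preliminaries about N-functions and weak solutions}

Since $g$ and $h$ are increasing,
\begin{equation}\label{equiv}
\tfrac t2\,g(\tfrac t2)\leq\Phi(t)\leq G(t)\quad\mbox{and}\quad\tfrac s2\,h(\tfrac s2)\leq\widetilde\Phi(s)\leq s\,h(s).
\end{equation}
In particular, $\Phi\in\Delta_2$ near infinity if and only if $g(2t)\leq Cg(t)$ for all large $t$. Young's inequality and the identity $\widetilde\Phi(g(s))=G(s)-\Phi(s)$ give
\begin{equation}\label{young}
t\,g(s)\leq G(s)+\Phi(t)\leq G(s)+G(t)\quad\forall s,t\geq0 .
\end{equation}
Hence, for every $M>0$,
\begin{equation}\label{slope}
\frac tM\leq1+\frac{G(t)}{G(M)}\quad\forall t\geq0 .
\end{equation}

We begin with a discrete form of $(\Phi_1)$.

\begin{lem}\label{series}
Condition $(\Phi_1)$ fails if and only if
\begin{equation}\label{sum}
\sum_{j\geq0}\frac{h(\Lambda^{j})}{h(\Lambda^{j+1})}<\infty\quad\mbox{for some }\Lambda>1 .
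\end{equation}
In this case $\Phi\in\Delta_2$ near infinity.
\end{lem}
\begin{pf}
Assume \eqref{sum}. For $s\in[\Lambda^{j-1},\Lambda^j]$, \eqref{equiv} gives
\[
\frac{\widetilde\Phi(s)}{\widetilde\Phi(2\Lambda^2s)}\leq\frac{h(s)}{h(\Lambda^2s)}\leq\frac{h(\Lambda^j)}{h(\Lambda^{j+1})},
\]
so $(\Phi_1)$ fails. Moreover, $h(\Lambda^{j+1})\geq2h(\Lambda^j)$ for large $j$, whence $g(2t)\leq\Lambda^2g(t)$ for large $t$.

Conversely, suppose that the integral in $(\Phi_1)$ converges for some $\Lambda$, and set $\Lambda_1=4\Lambda$. On the disjoint intervals $[2\Lambda_1^j,4\Lambda_1^j]$ we have
\[
\frac{\widetilde\Phi(s)}{\widetilde\Phi(\Lambda s)}\geq\frac1{2\Lambda}\,\frac{h(\Lambda_1^j)}{h(\Lambda_1^{j+1})}.
\]
Therefore \eqref{sum} holds with $\Lambda_1$.
\end{pf}

We denote by $\mathcal S(\Omega)$ the set of all $u\in W^{1,1}_{loc}(\Omega)$ with $G(|\nabla u|)\in L^1_{loc}(\Omega)$ for which there is a measurable vector field $F$ satisfying
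\[
F\cdot\nabla u\geq G(|\nabla u|),\qquad|F|\leq L\,g(|\nabla u|),\qquad\dv F=0\ \mbox{ in }\mathcal D'(\Omega).
\]
Note that $F\in L^1_{loc}$ by \eqref{young}. Weak solutions of \eqref{P} belong to $\mathcal S(\Omega)$, and this class is stable under $u\mapsto k\pm u$ for $k\in\R$.

The next two lemmas are of a known type, see \cite{Go} and \cite{BL} respectively. We include proofs to show that no $\Delta_2$-condition is involved.

\begin{lem}\label{test}
Let $u\in\mathcal S(\Omega)$. If $\zeta\in W^{1,1}(\Omega)$ has compact support and $\Phi(\lambda|\nabla\zeta|)\in L^1(\Omega)$ for some $\lambda>0$, then $\int_\Omega F\cdot\nabla\zeta\,dx=0$.
\end{lem}
\begin{pf}
Let $\zeta_n=\varrho_n*\zeta$ be mollifications. By \eqref{young} and Jensen's inequality,
\[
\lambda|F||\nabla\zeta_n|\leq L\big(G(|\nabla u|)+\varrho_n*\Phi(\lambda|\nabla\zeta|)\big).
\]
The right side converges in $L^1_{loc}$, and $\nabla\zeta_n\to\nabla\zeta$ a.e. The generalized dominated convergence theorem allows us to pass to the limit in $\int F\cdot\nabla\zeta_n\,dx=0$.
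\end{pf}

\begin{lem}\label{poinc}
There is $C_0=C_0(N)$ with the following property. Let $B$ be a ball, and let $w\in W^{1,1}(B)$ be nonnegative with $0<\mu:=|\{w>0\}|\leq|B|/2$. Then, for $b=C_0\mu^{1/N}$,
\[
\int_B\Phi(w/b)\,dx\leq\int_B\Phi(|\nabla w|)\,dx\quad\mbox{and}\quad\int_Bw\,dx\leq b\int_B|\nabla w|\,dx .
\]
\end{lem}
\begin{pf}
Set $E=\{w>0\}$. Since $w$ vanishes on half of $B$, the potential estimate \cite[Lemma 7.16]{GT} gives
\[
w(x)\leq C(N)\int_E|x-y|^{1-N}|\nabla w(y)|\,dy\quad\mbox{a.e. in }B.
\]
Also, $\int_E|x-y|^{1-N}dy\leq C(N)\mu^{1/N}$ for every $x$. Thus, for a suitable $C_0$, we have $w(x)/b\leq\int_EK(x,y)|\nabla w(y)|\,dy$, where $K\geq0$ is symmetric and $\int_EK(x,y)\,dy\leq1$. Apply Jensen's inequality, with $\Phi$ or with the identity, and integrate over $x\in E$.
\end{pf}

We say that $u\in W^{1,1}_{loc}(\Omega)$ is a {\it local minimizer} of $I_a$ if $\Phi(|\nabla u|)\in L^1_{loc}(\Omega)$ and no compactly supported $W^{1,1}$ perturbation lowers $I_a$ on the support of the perturbation. The following lemma relates minimizers and solutions; compare \cite{DeM}.

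\begin{lem}\label{EL}
Weak solutions of \eqref{Pa} are local minimizers of $I_a$. Locally bounded local minimizers of $I_a$ are weak solutions of \eqref{Pa}.
\end{lem}
\begin{pf}
The first claim follows from convexity and Lemma \ref{test}, because $\Phi(|\nabla v-\nabla u|/2)$ is integrable for any competitor $v$ of finite energy.

For the second, let $F=a\,g(|\nabla u|)\nabla u/|\nabla u|$ and take balls $B'\Subset B\Subset\Omega$. Choose a Lipschitz function $\psi$ with $\psi<\inf_Bu$ in $B'$ and $\psi>\sup_Bu$ near $\partial B$. For $\zeta\in C_0^\infty(B')$, $\lambda\in\R$ and $\varepsilon\in(0,1)$, compare $u$ in $B$ with $u-\varepsilon(u-\psi)_++\varepsilon\lambda\zeta$. The gradient changes only on $D=B\cap\{u>\psi\}\supset B'$, where it becomes $\nabla u+\varepsilon(Z-\nabla u)$ with $Z=\nabla\psi+\lambda\nabla\zeta\in L^\infty$.

By convexity, the difference quotients of the integrand are bounded above by $a\Phi(|Z|)$, and they decrease to $F\cdot(Z-\nabla u)$ as $\varepsilon\downarrow0$. By monotone convergence, this limit is integrable in $D$ and has a nonnegative integral. As $Z$ is bounded, we get $G(|\nabla u|)\in L^1(D)$. As $\lambda$ is arbitrary, we get $\int F\cdot\nabla\zeta\,dx=0$.
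\end{pf}

\section{Level set estimates and local boundedness}

In this section and the next one, $u\in\mathcal S(\Omega)$ and {\it all constants depend only on $N$ and $L$}. Balls written $B_r$ are concentric, and suprema, infima and oscillations are essential ones.

The first result is the iteration of \cite{AS} for an arbitrary N-function. We iterate the measure and the energy of the level sets together.

\begin{prop}\label{iter}
There is $\nu>0$ such that, if $B_r\Subset\Omega$, $k\in\R$, $M>0$ and
\[
\int_{B_r\cap\{u>k\}}\Big(1+\frac{G(|\nabla u|)}{G(M)}\Big)dx\leq\nu r^N,
\]
then $u\leq k+Mr$ a.e. in $B_{r/2}$.
\end{prop}
\begin{pf}
For $n\geq0$, define
\[
r_n=\frac r2+\frac r{2^{n+1}},\qquad k_n=k+Mr(1-2^{-n}),\qquad A_n=B_{r_n}\cap\{u>k_n\},
\]
\[
E_n=\int_{A_n}\frac{G(|\nabla u|)}{G(M)}\,dx,\qquad J_n=r^{-N}(|A_n|+E_n).
\]
We take $\nu\leq|B_{1/2}|/2$, and we may suppose that $|A_n|>0$ for every $n$. Then Lemma \ref{poinc} applies to $w=(u-k_n)_+$ in $B_{r_n}$, with $b=C_0|A_n|^{1/N}\leq C_0rJ_n^{1/N}$.

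Let $\eta\in C_0^\infty(B_{r_n})$ satisfy $0\leq\eta\leq1$, $\eta=1$ in $B_{r_{n+1}}$ and $|\nabla\eta|\leq C2^n/r$. By Lemma \ref{poinc} and the convexity of $\Phi$, the function $\eta w$ is admissible in Lemma \ref{test}. Using \eqref{young} and Lemma \ref{poinc} again, we obtain
\begin{align*}
\int_{A_{n+1}}G(|\nabla u|)\,dx&\leq\frac{C2^n}r\int_{A_n}w\,g(|\nabla u|)\,dx\\
&\leq\frac{C2^nb}r\int_{A_n}\big(G(|\nabla u|)+\Phi(w/b)\big)dx
\leq\frac{2C2^nb}r\int_{A_n}G(|\nabla u|)\,dx .
\end{align*}
Thus $E_{n+1}\leq C2^nJ_n^{1/N}E_n$. On the other hand, Lemma \ref{poinc} and \eqref{slope} give
\[
\frac{Mr}{2^{n+1}}|A_{n+1}|\leq\int_{B_{r_n}}w\,dx\leq b\int_{A_n}|\nabla u|\,dx\leq bM(|A_n|+E_n).
\]
Consequently,
\[
J_{n+1}\leq C2^nJ_n^{1+1/N}.
\]
If $C\nu^{1/N}\leq2^{-N}$, induction yields $J_n\leq2^{-nN}J_0\to0$, and the conclusion follows.
\end{pf}

\begin{corol}\label{bounded}
There is $C_1\geq1$ such that, if $B_r\Subset\Omega$, $M>0$ and $\int_{B_r}G(|\nabla u|)\,dx\leq r^NG(M)$, then
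\[
\osc_{B_{r/2}}u\leq C_1Mr .
\]
In particular, $u\in L^\infty_{loc}(\Omega)$.
\end{corol}
\begin{pf}
By \eqref{slope}, $\int_{B_r}|\nabla u|\,dx\leq CMr^N$. Let $\bar u$ be the mean of $u$ in $B_r$, and let $K\geq1$. Poincar\'e's inequality gives
\[
|B_r\cap\{u>\bar u+KMr\}|\leq Cr^N/K,
\]
while $G(KM)\geq KG(M)$. For $K$ large, Proposition \ref{iter} applies with level $\bar u+KMr$ and slope $KM$. It gives $u\leq\bar u+2KMr$ in $B_{r/2}$. The same argument applies to $-u$.
\end{pf}

For nonnegative solutions, an energy estimate comes from comparison with a cone.

\begin{lem}\label{cone}
If $B_r\Subset\Omega$, $u\geq0$ in $B_r$ and $k>0$, then
\[
\int_{B_{r/2}\cap\{u<k\}}G(|\nabla u|)\,dx\leq G\Big(\frac{4Lk}r\Big)\,|B_r\cap\{u<2k\}| .
\]
\end{lem}
\begin{pf}
Center the ball at $0$, and set $\psi=2k(1-|x|/r)$ and $D=B_r\cap\{u<\psi\}$. The function $(\psi-u)_+$ belongs to $W_0^{1,1}(B_r)$, and its extension by zero is admissible in Lemma \ref{test}. Hence, by \eqref{young},
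\[
\int_DG(|\nabla u|)\,dx\leq\frac{2Lk}r\int_Dg(|\nabla u|)\,dx\leq\frac12\int_D\Big(G(|\nabla u|)+G\Big(\frac{4Lk}r\Big)\Big)dx .
\]
It remains to observe that $B_{r/2}\cap\{u<k\}\subset D\subset\{u<2k\}$.
\end{pf}

\begin{corol}\label{density}
There is $\nu_1\in(0,1)$ such that, if $B_r\Subset\Omega$, $u\geq0$ in $B_r$, $k>0$ and $|B_r\cap\{u<2k\}|\leq\nu_1|B_r|$, then $u\geq k/2$ a.e. in $B_{r/4}$.
\end{corol}
\begin{pf}
Set $M=4Lk/r$ and $\varrho=r/(8L)$. If $x\in B_{r/4}$, then $B_\varrho(x)\subset B_{r/2}$. By Lemma \ref{cone},
\[
\int_{B_\varrho(x)\cap\{u<k\}}\Big(1+\frac{G(|\nabla u|)}{G(M)}\Big)dy\leq2\nu_1|B_r|\leq\nu\varrho^N,
\]
provided $\nu_1$ is small. Proposition \ref{iter}, applied to $-u$, gives $u\geq k-M\varrho=k/2$ in $B_{\varrho/2}(x)$.
\end{pf}

\section{Decay of the oscillation}

The following lower bound is the central estimate. It says that, up to constant factors in the slopes, the flux $g$ can drop by at most a fixed factor across a ball.

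\begin{prop}\label{harnack}
There are $R\geq2$, $\Lambda>1$ and $c\in(0,1)$ with the following property. If $B_{Rr}\Subset\Omega$, $u\geq0$ in $B_{Rr}$, $t>0$ and $|B_r\cap\{u\geq rt\}|\geq|B_r|/2$, then
\[
u\geq c\,r\,h\big(g(ct)/\Lambda\big)\quad\mbox{a.e. in }B_{r/4}.
\]
\end{prop}
\begin{pf}
Center the balls at $0$. The proof has two steps.

\begin{flushleft}\textbf{Step 1: A logarithmic estimate.}\end{flushleft}
Let $M>0$ and $R\geq2$ be arbitrary. For $\sigma\geq0$, define
\[
z(\sigma)=h\big(e^\sigma g(M)\big)\geq M,\qquad P(\sigma)=\frac r{2L}\int_0^\sigma z(\tau)\,d\tau .
\]
Then $P$ is a $C^1$ bijection of $[0,\infty)$ with Lipschitz inverse. The function $w=P^{-1}(u)$ satisfies
\begin{equation}\label{w}
\nabla w=\frac{2L}r\,\frac{\nabla u}{z(w)}\qquad\mbox{and}\qquad g(z(w))=e^wg(M).
\end{equation}
Set
\[
\chi=e^{-|x|/r-w},\qquad\zeta=(\chi-e^{-R})_+,\qquad D=B_{Rr}\cap\{w<R-|x|/r\}.
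\]
Since $w\geq0$, we have $\zeta\in W_0^{1,1}(B_{Rr})$. Its gradient is bounded by a multiple of $1+|\nabla u|$, so Lemma \ref{test} gives
\[
\int_D\chi\,F\cdot\nabla w\,dx=-\frac1r\int_D\chi\,F\cdot\frac x{|x|}\,dx .
\]
By \eqref{w} and \eqref{young},
\[
2\int_D\chi\,\frac{G(|\nabla u|)}{z(w)}\,dx\leq\int_D\chi\,g(|\nabla u|)\,dx\leq\int_D\chi\Big(\frac{G(|\nabla u|)}{z(w)}+g(z(w))\Big)dx .
\]
Absorb the first term on the right, divide by $g(M)$ and use \eqref{w}. We find
\[
\int_De^{-|x|/r}\,\frac{G(|\nabla u|)}{G(z(w))}\,dx\leq\int_{\R^N}e^{-|x|/r}dx=Cr^N .
\]
Now $B_r\cap\{w<R-1\}\subset D$. Hence \eqref{slope}, with $z(w)$ in place of $M$, shows that $\bar w=\min\{w,R-1\}$ satisfies
\begin{equation}\label{log}
\int_{B_r}|\nabla\bar w|\,dx\leq Cr^{N-1},
\end{equation}
where $C$ is independent of $M$ and $R$.

\begin{flushleft}\textbf{Step 2: Choice of the constants.}\end{flushleft}
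Suppose that
\begin{equation}\label{bad}
|B_r\cap\{w<1\}|>\nu_1|B_r|.
\end{equation}
By \eqref{log} and Poincar\'e's inequality, the means of $\bar w$ over $B_r\cap\{w<1\}$ and over $B_r\cap\{u\geq rt\}$ differ by at most a constant. Therefore
\[
\min\{P^{-1}(rt),R-1\}\leq\sigma_0,
\]
where $\sigma_0\geq1$ depends only on $N$ and $L$. We now fix
\[
R=\sigma_0+2,\qquad\Lambda=e^{\sigma_0},\qquad c=\min\Big\{\frac1{\sigma_0},\frac1{8L}\Big\},\qquad M=h\big(g(ct)/\Lambda\big).
\]
Then $z(\sigma_0)=ct$, and \eqref{bad} would imply
\[
rt\leq P(\sigma_0)\leq\frac{r\sigma_0}{2L}\,ct<rt .
\]
So \eqref{bad} is false. As $P(1)\geq rM/(2L)$, Corollary \ref{density} applies with $2k=rM/(2L)$. It gives $u\geq rM/(8L)$ in $B_{r/4}$.
\end{pf}

From now on we write, for a given center $x_0$,
\[
\omega(r)=\osc_{B_r(x_0)}u\qquad\mbox{and}\qquad T(t)=h\big(g(t)/\Lambda\big).
\]
The function $T$ is increasing, and $T(t)<t$ for $t>0$.

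\begin{corol}\label{decay}
There are $\theta,c\in(0,1)$ such that, whenever $B_r(x_0)\Subset\Omega$,
\[
\omega(\theta r)\leq\omega(r)-c\,r\,T\Big(\frac{c\,\omega(r)}r\Big).
\]
\end{corol}
\begin{pf}
We may assume $\omega(r)>0$. One of the functions $u-\inf_{B_r}u$ and $\sup_{B_r}u-u$ is at least $\omega(r)/2$ on half of $B_{r/R}$. Apply Proposition \ref{harnack} to it, with radius $r/R$ and $t=\omega(r)/r$. The claim follows with $\theta=1/(4R)$ and with $c/R$ in place of $c$.
\end{pf}

\section{Construction of singular solutions}

In this section $N=2$, and $\Lambda>1$ is an arbitrary number. Constants may depend on $\Lambda$ and $\Phi$, but not on the index $j$ or on the point. We write $f\approx f'$ when $f/f'$ lies between two such positive constants. Define
\[
t_j=h(\Lambda^j),\qquad y_j=\Lambda^2\,\frac{t_{j-1}}{t_j},\qquad Y_j=y_1+\dots+y_j,
\]
\[
\rho_j=\ln\frac{t_j}{t_0}+Y_j,\qquad r_j=e^{-\rho_j},
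\]
with $Y_0=0$. Since $s+\Lambda^2e^{-s}\geq1+2\ln\Lambda$ for every real $s$,
\begin{equation}\label{gap}
\rho_j-\rho_{j-1}\geq1+2\ln\Lambda\qquad\mbox{and}\qquad0<y_j\leq\Lambda^2 .
\end{equation}
Let $B=B_{r_1}(0)$, and let $\mathcal R_j=\{r_{j+1}<|x|<r_j\}$ for $j\geq1$.

We divide the plane into sectors, as in the linear examples of Piccinini and Spagnolo \cite{PS}. Near the $x_1$-axis the flux is carried by a small gradient. Near the $x_2$-axis a comparable flux is carried by a gradient of size $\omega(|x|)/|x|$.

\begin{lem}\label{pair}
There are a bounded function $u\in W^{1,1}(B)$, locally Lipschitz in $B\setminus\{0\}$, and a divergence free field $F\in L^1(B)$ such that:
\begin{description}
\item[$(i)$] Off the axes and the diagonals, $\nabla u$ and $F$ are continuous, and $F$ is a positive multiple of $\nabla u$.
\item[$(ii)$] $c\,t_{j-1}\leq|\nabla u|\leq t_{j+1}$ and $|F|\approx\Lambda^j$ a.e. in $\mathcal R_j$.
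\item[$(iii)$] $|F||\nabla u|\in L^1(B)$.
\item[$(iv)$] $u=0$ on the $x_2$-axis, and $u\geq c\,e^{-Y_j}$ on $\mathcal R_j\cap\{x_1=x_2>0\}$.
\end{description}
\end{lem}
\begin{pf}
We use the conformal coordinates $(\rho,\vartheta)$ given by $x=e^{-\rho}(\cos\vartheta,\sin\vartheta)$.

\begin{flushleft}\textbf{Step 1: The radial profiles.}\end{flushleft}
For $\rho\in\R$, set
\[
\kappa(\rho)=\frac12\sum_{i\geq1}y_i\,e^{-|\rho-\rho_i|},\qquad U(\rho)=\exp\Big(-\int_{-\infty}^\rho\kappa(\tau)\,d\tau\Big).
\]
By \eqref{gap}, $0<\kappa\leq C$. Moreover, $\ln\kappa$ and $\ln U$ are Lipschitz. Let $\rho\in[\rho_j,\rho_{j+1}]$ with $j\geq1$. Integrating term by term, we get $|\int_{-\infty}^\rho\kappa\,d\tau-Y_j|\leq\kappa(\rho)$. Also, $\kappa(\rho)\geq\frac12y_je^{\rho_j-\rho}$. It follows that
\begin{equation}\label{U}
U(\rho)\approx e^{-Y_j},\qquad e^\rho U(\rho)\leq Ct_{j+1},\qquad e^\rho\kappa(\rho)U(\rho)\geq c\,y_jt_j\geq c\,t_{j-1}.
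\end{equation}

Next, take the piecewise affine function which vanishes for $\rho\leq0$ and equals $j\ln\Lambda$ at $\rho_j$. Let $\ell$ be a mollification of it. By \eqref{gap}, $0\leq\ell'\leq1/2$. Set $W=e^{\ell-\rho}$ and $\beta=1-\ell'$. Then
\begin{equation}\label{W}
W'=-\beta W,\qquad\tfrac12\leq\beta\leq1,\qquad e^\rho W(\rho)\approx\Lambda^j\ \mbox{ in }[\rho_j,\rho_{j+1}].
\end{equation}

\begin{flushleft}\textbf{Step 2: An orthogonal pair in the first quadrant.}\end{flushleft}
Let $\gamma=\pi/4$. For $0\leq\vartheta\leq\gamma$, define $\sigma=\sigma(\rho,\vartheta)$, $u$ and $v$ by
\[
\int_\rho^\sigma\frac{d\tau}{\beta(\tau)}=\frac{\vartheta^2-\gamma^2}2,\qquad u=U(\sigma),\qquad v=\frac\vartheta\gamma\,W(\rho).
\]
Here $\sigma_\rho=\beta(\sigma)/\beta(\rho)$ and $\sigma_\vartheta=\beta(\sigma)\vartheta$. Therefore
\begin{equation}\label{S1}
\begin{aligned}
-(u_\rho,u_\vartheta)&=\kappa(\sigma)U(\sigma)\frac{\beta(\sigma)}{\beta(\rho)}\,\big(1,\beta(\rho)\vartheta\big),\\
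(v_\vartheta,-v_\rho)&=\frac{W(\rho)}\gamma\,\big(1,\beta(\rho)\vartheta\big).
\end{aligned}
\end{equation}
For $\gamma\leq\vartheta\leq\pi/2$, put $\vartheta'=\pi/2-\vartheta$ and define instead
\[
\int_\rho^\sigma\frac{d\tau}{\kappa(\tau)}=\frac{\vartheta'^2-\gamma^2}2,\qquad u=\frac{\vartheta'}\gamma\,U(\rho),\qquad v=W(\sigma).
\]
Now $\sigma_\rho=\kappa(\sigma)/\kappa(\rho)$ and $\sigma_\vartheta=-\kappa(\sigma)\vartheta'$. Therefore
\begin{equation}\label{S2}
\begin{aligned}
-(u_\rho,u_\vartheta)&=\frac{U(\rho)}\gamma\,\big(\kappa(\rho)\vartheta',1\big),\\
(v_\vartheta,-v_\rho)&=\beta(\sigma)W(\sigma)\frac{\kappa(\sigma)}{\kappa(\rho)}\,\big(\kappa(\rho)\vartheta',1\big).
\end{aligned}
\end{equation}
Since $\beta$ and $\kappa$ are continuous, positive and bounded, in both sectors $\sigma$ is well defined and of class $C^1$, and $|\sigma-\rho|\leq C$. On the ray $\vartheta=\gamma$, both definitions give $u=U(\rho)$ and $v=W(\rho)$.

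\begin{flushleft}\textbf{Step 3: Extension and estimates.}\end{flushleft}
We have $u=0$ for $\vartheta=\pi/2$ and $v=0$ for $\vartheta=0$. Extend $u$ to be odd in $x_1$ and even in $x_2$, and extend $v$ to be even in $x_1$ and odd in $x_2$. Both functions are locally Lipschitz away from the origin. Let $F=(\partial_2v,-\partial_1v)$. In the polar frame,
\[
\nabla u=e^\rho(-u_\rho,u_\vartheta)\qquad\mbox{and}\qquad F=e^\rho(v_\vartheta,v_\rho).
\]
Thus \eqref{S1} and \eqref{S2} give $(i)$ in the first quadrant, and the reflections preserve it.

The functions $\kappa$, $U$ and $W$ have comparable values at $\sigma$ and at $\rho$. Hence $|F|\approx e^\rho W$ in both sectors, while $|\nabla u|\approx e^\rho\kappa U$ in the first one and $|\nabla u|\approx e^\rho U$ in the second. After multiplying $u$ by a small positive constant, $(ii)$ and $(iv)$ follow from \eqref{U} and \eqref{W}.

Finally, $|\nabla u|\leq C|x|^{-1}$ and $|F|\leq C|x|^{-1/2}$ in $B$, which gives $(iii)$. The functions $u$ and $v$ are bounded in $B$ and have integrable gradients, so they belong to $W^{1,1}(B)$. In particular, $\dv F=0$ in the whole of $B$.
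\end{pf}

\begin{prop}\label{example}
There are a measurable, bounded, symmetric matrix field $\mathcal A\geq Id$ and a bounded weak solution $u$ of \eqref{matrix} in $B$ such that
\begin{equation}\label{lower}
\osc_{B_{r_j}(0)}u\geq c\,e^{-Y_j}\quad\forall j\geq1 .
\end{equation}
If $\Phi\in\Delta_2$ near infinity, one can take $\mathcal A=a(x)Id$.
\end{prop}
\begin{pf}
Let $u$ and $F$ be given by Lemma \ref{pair}. Since we may multiply $F$ by a constant, it suffices to find $\mathcal A$ with eigenvalues between two positive constants.

\begin{flushleft}\textbf{Case 1.} $\Phi\in\Delta_2$ near infinity.\end{flushleft}
By $(ii)$, $g(|\nabla u|)\approx\Lambda^j\approx|F|$ in $\mathcal R_j$. Hence $a=|F|/g(|\nabla u|)\approx1$, and $(i)$ gives $F=a\,g(|\nabla u|)\nabla u/|\nabla u|$. By $(iii)$, $G(|\nabla u|)\in L^1(B)$. Inequality \eqref{lower} follows from $(iv)$ and the continuity of $u$ away from the origin.

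\begin{flushleft}\textbf{Case 2.} $\Phi$ is arbitrary.\end{flushleft}
We keep $F$ and increase $|\nabla u|$ by adding small pyramids, a device taken from \cite{Ce}. Let $O$ be the union of the $\mathcal R_j$, with the axes and the diagonals removed. By $(ii)$, there is $K$ such that
\[
m_0(x):=\max\{|\nabla u(x)|,t_{j-1}\}\leq K|\nabla u(x)|\quad\mbox{in }O\cap\mathcal R_j .
\]
Also, $m_0(x)\leq t_{j+1}$ there. Given $x\in O\cap\mathcal R_j$, choose $\eta\neq0$, orthogonal to $\nabla u(x)$, with
\[
m_0(x)<|\nabla u(x)\pm\eta|<\min\{2m_0(x),t_{j+2}\}.
\]
Consider the strict inequalities
\begin{equation}\label{open}
t_{j-1}<|\xi|<t_{j+2},\qquad|\xi|<2K|\nabla u(x')|,\qquad F(x')\cdot\xi>\tfrac12|F(x')||\nabla u(x')| .
\end{equation}
They hold for $x'=x$ and $\xi=\nabla u(x)\pm\eta$. Let $V=\{\pm\eta\pm\delta\eta^\perp\}$, where $\delta>0$ is small. By continuity, \eqref{open} holds for $\xi=\nabla u(x')+e$, for all $e\in V$ and all $x'$ in a neighborhood of $x$.

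Hence $O$ is, up to a null set, a countable disjoint union of open squares, on each of which one such set $V$ works. The pyramid
\[
x'\mapsto\Big(1-\max_{e\in V}e\cdot x'\Big)_+
\]
is supported in a rhombus, where its gradient lies in $V$ a.e. By Vitali's covering theorem, we can fill each square, up to a null set, with disjoint small homothetic copies of the corresponding rhombus. On each copy we place the rescaled pyramid with the same gradients and with height at most $1$.

Let $\zeta$ be the sum of all these pyramids. The partial sums are uniformly Lipschitz on compact subsets of $B\setminus\{0\}$, and their gradients are bounded by $C|\nabla u|$. Thus $\tilde u=u+\zeta$ is bounded, is locally Lipschitz in $B\setminus\{0\}$, and belongs to $W^{1,1}(B)$. Moreover, \eqref{open} holds a.e. with $\xi=\nabla\tilde u$. Since $\zeta=0$ on the axes and the diagonals, $\tilde u$ satisfies \eqref{lower}.

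From \eqref{open} we get
\[
g(|\nabla\tilde u|)\approx|F|,\qquad F\cdot\nabla\tilde u\geq c|F||\nabla\tilde u|,\qquad G(|\nabla\tilde u|)\leq C|F||\nabla u|\in L^1(B).
\]
Set $e=\nabla\tilde u/|\nabla\tilde u|$, $f=F/g(|\nabla\tilde u|)$ and
\[
\mathcal A=\frac{f\otimes f}{f\cdot e}+Id-e\otimes e .
\]
This matrix is symmetric and positive definite, and $\mathcal Ae=f$. The pairs $(e,f)$ stay in a compact subset of $\{|e|=1,\ f\cdot e>0\}$, so the eigenvalues of $\mathcal A$ lie between two positive constants. Therefore $\tilde u$ is the required solution.
\end{pf}

For $N\geq3$, we regard the solution as a function on $B\times\R^{N-2}$ and restrict it to the ball of radius $r_1$. The coefficient is extended independently of the new variables, with the identity as the new diagonal block in Case 2. Inequality \eqref{lower} is unchanged.

\section{Proof of Theorem~\ref{T1}}

Local boundedness was proved in Corollary \ref{bounded}. We treat $a)$ and $b)$ separately.

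\subsection{Part I: Continuity}

Assume $(\Phi_1)$, and let $u\in\mathcal S(\Omega)$. It is enough to show that $\omega(r)\to0$ as $r\to0$, for every center $x_0\in\Omega$. Suppose instead that $\omega(r)\geq\omega_0>0$ for all $r\leq r_0$, where $B_{r_0}(x_0)\Subset\Omega$.

Let $\Lambda$, $\theta$ and $c$ be the constants of Corollary \ref{decay}, and set $s_n=c\,\omega_0/(\theta^nr_0)$. Then
\[
\omega(\theta^nr_0)-\omega(\theta^{n+1}r_0)\geq c^2\omega_0\,\frac{T(s_n)}{s_n},
\]
and so $\sum_nT(s_n)/s_n<\infty$. In particular, $T(s_{n+1})\leq\theta s_{n+1}=s_n$ for large $n$, that is,
\[
g(s_{n+1})\leq\Lambda g(s_n).
\]

Put $\tau_j=h(\Lambda^{2j})$. For large $j$, choose $n=n(j)$ with $s_n\leq\tau_{j+1}<s_{n+1}$. Then $g(s_n)>\Lambda^{2j+1}$, whence
\[
\tau_j<T(s_n)<s_n\leq\tau_{j+1}.
\]
The indices $n(j)$ are therefore distinct, and $\tau_j/\tau_{j+1}\leq T(s_{n(j)})/s_{n(j)}$. Thus \eqref{sum} holds with $\Lambda^2$, which contradicts $(\Phi_1)$ by Lemma \ref{series}.

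Now assume that $(\Phi_1)$ fails, and take $\Lambda$ as in \eqref{sum}. Then $(Y_j)$ is bounded, and $\Phi\in\Delta_2$ near infinity by Lemma \ref{series}. Proposition \ref{example} gives a bounded weak solution of \eqref{Pa} whose oscillation at the origin does not tend to zero. It is a local minimizer of $I_a$ by Lemma \ref{EL}. This proves $a)$.

\subsection{Part II: H\"older continuity}

Assume $(\Phi_2)$. By \eqref{equiv}, $g(t)\geq t^{\varepsilon}$ for large $t$, where $\varepsilon=p-1$. The growth of $g$ may be concentrated in rare and very large jumps, so Corollary \ref{decay} alone does not suffice. We shall see that a large jump produces a correspondingly large gain.

Let $u\in\mathcal S(\Omega)$ and $B_{r_0}(x_0)\Subset\Omega$, and fix $s_0>\omega(r_0)/r_0$. For $s>0$, let $m(s)$ be the least nonnegative number such that
\begin{equation}\label{m}
\omega(r)\leq\max\{sr,m(s)\}\quad\forall r\in(0,r_0].
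\end{equation}
The function $m$ is nonincreasing and is bounded by $\omega(r_0)$.

\begin{lem}\label{rules}
If $s\geq s_0$ and $s'\geq4Ls$, then
\begin{equation}\label{R1}
m(s/\theta)\leq\Big(1-\frac{c\,T(cs/2)}s\Big)m(s)
\end{equation}
and
\begin{equation}\label{R2}
m(2C_1s')\leq C_1\,\frac{s'}s\Big(\frac{|B_1|\,g(4Ls)}{g(s')}\Big)^{1/N}m(s).
\end{equation}
\end{lem}
\begin{pf}
We may assume $m(s)>0$. Set $r=m(s)/s<r_0$. By \eqref{m}, $\omega(r')\leq sr'$ for all $r'\in[r,r_0]$.

If $\omega(r)\geq sr/2$, Corollary \ref{decay} gives $\omega(\theta r)\leq sr-c\,r\,T(cs/2)$. If $\omega(r)<sr/2$, the same bound holds because $c\,T(cs/2)\leq s/2$. For $r'\in[\theta r,r_0]$ we have $\omega(r')\leq(s/\theta)r'$. This proves \eqref{R1}.

Define $\lambda>0$ by $\lambda^N|B_1|\,g(4Ls)=g(s')$. If $\lambda<2$, then \eqref{R2} follows from the monotonicity of $m$. Let $\lambda\geq2$, and apply Lemma \ref{cone} to $u-\inf_{B_r}u$ with $k=sr$. For every $\varrho\in[r/\lambda,r/2]$, we obtain
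\[
\int_{B_\varrho}G(|\nabla u|)\,dx\leq|B_1|\,r^NG(4Ls)\leq\varrho^NG(s').
\]
By Corollary \ref{bounded}, $\omega(r')\leq2C_1s'r'$ for $r'\in[r/(2\lambda),r/4]$. For $r'\in[r/4,r_0]$ this inequality holds too, since $\omega(r')\leq4sr'$ there. For $r'\leq r/(2\lambda)$, monotonicity gives $\omega(r')\leq C_1s'r/\lambda$. This proves \eqref{R2}.
\end{pf}

Fix
\[
D=\max\big\{4L,\ 2C_1,\ 2/(c\theta),\ \Lambda^{2/\varepsilon}\big\}.
\]
For $b\geq Ds_0$, write $q=g(Db)/g(b)$. We claim that
\begin{equation}\label{block}
m(D^2b)\leq(\Lambda/q)^{\beta_0}\,m(b/D)
\end{equation}
for some $\beta_0=\beta_0(N,L,p)>0$.

If $q\leq\Lambda$, this follows from monotonicity. If $q>\Lambda$, then $T(Db)\geq b$. We use \eqref{R1} with $s=2Db/c$, and \eqref{R2} with $s=b/(4L)$ and $s'=Db$. They give
\[
m(D^2b)\leq\min\Big\{1-\frac{c^2}{2D},\ C_2D\,q^{-1/N}\Big\}\,m(b/D),
\]
where $C_2=C_2(N,L)\geq1$. Put $q_0=(C_2D)^{2N}$, and choose $\beta_0\in(0,1/(2N)]$ with $q_0^{-\beta_0}\geq1-c^2/(2D)$. The first term in the minimum is at most $q^{-\beta_0}$ when $q\leq q_0$. The second is at most $q^{-\beta_0}$ when $q\geq q_0$. This proves \eqref{block}.

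Let $m_n=m(D^n)$, and fix $n_0\geq1$ with $D^{n_0-1}\geq s_0$. Suppose first that all $m_n$ are positive, and multiply the inequalities \eqref{block} for $b=D^n$, $n_0\leq n<k$. The products telescope, so that for large $k$,
\[
m_{k+1}^3\leq m_{k+1}m_km_{k-1}\leq\omega(r_0)^3\Big(\frac{\Lambda^kg(D^{n_0})}{g(D^k)}\Big)^{\beta_0}\leq CD^{-k\varepsilon\beta_0/2}.
\]
The same bound on $m_{k+1}^3$ holds if $m_{k+1}=0$, and if $m_{k+1}>0$ all the earlier terms are positive. Hence $m(s)\leq Cs^{-\beta_1}$ for all $s\geq1$, where $\beta_1=\varepsilon\beta_0/6$. Taking $s=r^{-1/(1+\beta_1)}$ in \eqref{m}, we conclude that
\[
\omega(r)\leq Cr^\alpha\quad\mbox{for }r\leq\min\{1,r_0\},\qquad\alpha=\frac{\beta_1}{1+\beta_1}.
\]
Since $u$ is locally bounded, $r_0$, $s_0$ and $C$ can be chosen uniformly for $x_0$ in a compact subset of $\Omega$. Thus $u\in C^{0,\alpha}_{loc}(\Omega)$.

Finally, assume that $(\Phi_2)$ fails, and use Proposition \ref{example} with $\Lambda=2$. By \eqref{equiv}, for every $\varepsilon>0$ there are arbitrarily large $t$ with $g(t)<t^\varepsilon$. If $t_{j-1}\leq t<t_j$, then $2^{j-1}<t_j^\varepsilon$. Hence $\liminf_j j/\ln t_j=0$. As $Y_j\leq4j$ and $\rho_j\geq\ln(t_j/t_0)$, we get
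\[
\liminf_{j\to\infty}\frac{Y_j}{\rho_j}=0 .
\]
By \eqref{lower}, $\osc_{B_{r_j}(0)}u\geq c\,r_j^{Y_j/\rho_j}$. So $u$ is not H\"older continuous in any neighborhood of the origin, and $b)$ is proved. \fim

\medskip
\noindent\textbf{Proof of Corollary \ref{C1}.} We apply Lemma \ref{series} and Theorem \ref{T1}, with $t_j=h(\Lambda^j)$.

For logarithmic hardening, $e^{s-1}-1\leq h(s)\leq e^s-1$. For the Prandtl--Eyring model, $h(s)=\sinh(s^{1/\beta})$. In both cases \eqref{sum} holds.

If $g(t)=t^{1/\ln\ln t}$ for large $t$, the mean value theorem gives
\[
\ln(t_{j+1}/t_j)=(1+o(1))\ln\Lambda\,\ln j,
\]
so \eqref{sum} holds for $\Lambda>e$. If $g(t)=t^{1/\ln\ln\ln t}$ for large $t$, then
\[
\ln(t_{j+1}/t_j)=(1+o(1))\ln\Lambda\,\ln\ln j,
\]
so the series in \eqref{sum} diverges for every $\Lambda>1$. In this last case $(\Phi_1)$ holds, while $(\Phi_2)$ fails because $g(t)=t^{o(1)}$. \fim

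\end{document}
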